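\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Pn}{\operatorname{P}(n)}
\newcommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Period Bounds for Constraint Satisfaction Problems on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Periodic constraint satisfaction, domino problem, cone decompositions, degree bounds}

\begin{abstract}
We show that a satisfiable translation-invariant constraint problem on $\Z^d$ has a periodic solution whenever its relations are preserved by a weak near-unanimity operation. The period is polynomial in the size of the problem and at most doubly exponential in $d$. This gives a dichotomy: for every finite constraint language and every $d\geq2$, the periodic constraint satisfaction problem is either solvable in polynomial time or undecidable. To obtain the bound, we carry the counting argument with cone decompositions, used by Dub\'e and by Aschenbrenner and Leykin for Gr\"obner bases, over to systems of cosets in finite non-abelian groups.
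\end{abstract}

\maketitle

\section*{Introduction}

Whether a finite list of local rules can be obeyed at every point of $\Z^2$ is undecidable, by Berger's solution \cite{Be} of Wang's domino problem. In the theory of constraint satisfaction one fixes the set $\Gamma$ of relations from which the rules are built, and asks how the difficulty depends on $\Gamma$. For finitely many variables the answer is the theorem of Bulatov \cite{Bu} and Zhuk \cite{Z1}: the problem $\operatorname{CSP}(\Gamma)$ is solvable in polynomial time if $\Gamma$ is preserved by a weak near-unanimity operation, and is NP-complete otherwise.

Freedman \cite{Fr} proposed comparing finite satisfiability problems with their trans\-la\-tion-invariant versions, and showed that on $\Z^2$ the contrast between 2-SAT and 3-SAT becomes one between decidability and undecidability. Periodic problems over the Boolean domain were studied further in \cite{MHSR}. Chen \cite{Ch} considered arbitrary finite domains and found two classes of languages with polynomial-time algorithms. In symbolic dynamics, Kitchens and Schmidt \cite{KS} proved that periodic points are dense in group shifts, which leads to decision procedures for such shifts; see also \cite{BeK}. To our knowledge it has remained open which languages have a decidable periodic problem, and which have a tractable one. We answer both questions.

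Let $\Gamma$ be a finite set of relations on a finite set $A$. A \textbf{periodic instance} of dimension $d\geq1$ has the set of variables $V=\Z^d\times\{1,\dots,r\}$. It is given by $s$ constraints
$$(x_{w_1},\dots,x_{w_j})\in R\qquad\big(R\in\Gamma,\ w_i\in\{0,\dots,\rho\}^d\times\{1,\dots,r\}\big),$$
each imposed together with all its translates under $\Z^d$. Its \textbf{size} is $n=\max\{2,r,s,\rho\}$; in algorithmic statements the offsets are written in unary. A solution has \textbf{period} $N$ if it is invariant under $N\Z^d$. A \textbf{weak near-unanimity \textup{(}WNU\textup{)} operation} is an operation $f$ of arity at least $2$ satisfying
$$f(y,x,\dots,x)=f(x,y,x,\dots,x)=\cdots=f(x,\dots,x,y).$$
Our main result is the following.

\begin{theorem}\label{main}
Suppose $\Gamma$ is preserved by a WNU operation. There is a constant $c=c(\Gamma)$ such that every satisfiable periodic instance over $\Gamma$ of dimension $d$ and size $n$ has a solution of period at most $n^{2^{cd}}$.
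\end{theorem}

The dividing line of the finite theory therefore persists on $\Z^d$, where it needs no hypothesis from complexity theory:

\begin{cor}\label{dichotomy}
Fix $\Gamma$ and $d\geq2$. If $\Gamma$ is preserved by a WNU operation, then satisfiability of $d$-dimensional periodic instances over $\Gamma$ is decidable in polynomial time. Otherwise it is undecidable.
\end{cor}

\begin{cor}\label{sft}
Every non-empty subshift of finite type in $A^{\Z^d}$ which is closed under a WNU operation on $A$, applied coordinatewise, has a point with finite orbit.
\end{cor}

The bound rests on an idea of Dub\'e \cite{Du}, which Aschenbrenner and Leykin \cite{AL} adapted to algebras of solvable type. One decomposes both an ideal and a complement of it into cones, and compares two expressions for a single Hilbert function. No change of coordinates is involved, and we shall see that linearity is not needed either: indices of subgroups can take the place of dimensions.

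To state the outcome, call the set of variables of a translated constraint its \textbf{scope}. Attach a finite group $G_w$ to each variable $w$ of a periodic instance, and a subgroup $H_S\leq\prod_{w\in S}G_w$ to each scope $S$. We call this system \textbf{stationary} if for each $\lambda\in\Z^d$ there are isomorphisms $G_{w+\lambda}\to G_w$ ($w\in V$) which carry $H_{S+\lambda}$ onto $H_S$ for all $S$. No compatibility between different $\lambda$ is required. A \textbf{cube of side $R$} is a translate of $\{0,\dots,R\}^d\times\{1,\dots,r\}$.

\begin{theorem}\label{coset}
Let $(G_w,H_S)$ be a stationary system on the scopes of an instance of size $n$, with $\#S\leq k$ and $\#G_w\leq\gamma$, where $k\geq1$, $\gamma\geq2$. Choose arbitrary left cosets $g_SH_S$. If the conditions $x|_S\in g_SH_S$ can be satisfied on every cube of side
$$R=(4dn\gamma^k)^{6^{d+1}},$$
then they can be satisfied on all of $V$.
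\end{theorem}

We prove Theorem~\ref{main} by shrinking the sets of values of the variables in a periodic way, following Zhuk's division of finite algebras into types. The hardest type is that of an affine quotient. There we must show that the linear equations valid in the quotient have short range, although they may be forced by non-linear constraints. We attach to the instance a system of permutation groups, which is stationary but need not be periodic, and apply Theorem~\ref{coset} to it.

Several other ingredients have predecessors. Counting along a chain of subgroups is standard in computational group theory \cite{FHL}. Retractions of instances by polynomial maps were used by Mar\'oti \cite{Ma}. The first half of the proof of Lemma~\ref{path} is an argument from tame congruence theory \cite[Chapter~4]{HM}. Probabilities were used to choose among absorbing subuniverses in \cite{BK2}, and the homogenization in Lemma~\ref{AR} follows Lazard \cite{La}. We have not tried to optimize exponents. For general $\Gamma$ we bound the periods of solutions only, and leave open whether an unsatisfiable instance must already fail on a cube of polynomial side.

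\subsection{Organization of the paper}
Section~1 contains the numerical form of Dub\'e's argument, and Section~2 collects facts about finite algebras. Theorem~\ref{coset} is proved in Section~3. Sections~4 and~5 construct the periodic reductions. In Section~6 we deduce Theorem~\ref{main} and its corollaries.

\section{Down-sets and Cone Decompositions}

\subsection{Cones}
For $\alpha\in\N^\ell$, the degree $\abs\alpha$ is the sum of its entries. A \textbf{down-set} is a subset $O$ of $\N^\ell$ closed downwards in the componentwise order, that is, the set of exponents of the monomials outside a monomial ideal. Its \textbf{corners} are the minimal elements of $\N^\ell\setminus O$. We write $H_O(t)$ for the number of elements of $O$ of degree $t$.

A \textbf{cone} is a set $\alpha+\N^I$ with $I\subseteq\{1,\dots,\ell\}$. It has dimension $\#I$ and degree $\abs\alpha$. A cone of dimension $i\geq1$ and degree $e$ has $\binom{t-e+i-1}{i-1}$ elements of each degree $t\geq e$. The next statement summarizes the theory of exact cone decompositions; see \cite{Du} or \cite[Section~4]{AL}.

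\begin{prop}\label{exact}
Every down-set $O\subseteq\N^\ell$ has a partition into finitely many cones, with associated integers $b_0\geq b_1\geq\cdots\geq b_{\ell+1}=0$ \textup{(}the Macaulay constants\textup{)}, such that:
\begin{enumerate}
\item for $1\leq i\leq\ell$ there are $b_i-b_{i+1}$ cones of dimension $i$, of degrees $b_{i+1},\dots,b_i-1$;
\item $b_0$ is the least natural number exceeding the degrees of all the cones;
\item every corner of $O$ has degree at most $b_0$.
\end{enumerate}
\end{prop}

\subsection{A weighted form of Dub\'e's estimate}
We shall compare Hilbert functions with real weights. What matters is that the weights are bounded away from zero.

\begin{lemma}\label{weighted}
Let $Z\geq2$ be an integer and $O_1,\dots,O_m\subseteq\N^\ell$ down-sets, $m\leq Z$. Let $\delta_j\in\{0,\dots,Z\}$, $\omega_j\in[1/Z,Z]$ and $\omega\in[0,Z]$ satisfy
\begin{equation}\label{identity}
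\sum_{j=1}^m\omega_j\,H_{O_j}(t-\delta_j)=\omega\binom{t+\ell-1}{\ell-1}\qquad\text{for all $t\in\N$.}
\end{equation}
Then all corners of all $O_j$ have degree at most $(Z+\ell)^{6^\ell}$.
\end{lemma}

\begin{proof}
Decompose each $O_j$ as in Proposition~\ref{exact}, with constants $b_{j,i}$. Put $y=Z+\ell$ and $y_i=y+\max_jb_{j,i}$, so that $y_{\ell+1}=y$. Let $P_j$ be the sum of the counting polynomials of the cones of positive dimension in $O_j$. By \eqref{identity},
\begin{equation}\label{polys}
\sum_j\omega_jP_j(T-\delta_j)=\omega\binom{T+\ell-1}{\ell-1}.
\end{equation}
For $e\geq0$ and $i\leq h\leq\ell$, the coefficient of $T^{i-1}/(i-1)!$ in $\binom{T-e+h-1}{h-1}$ has absolute value at most $(e+\ell)^{h-i}$, and equals $1$ if $h=i$. Comparing these coefficients in \eqref{polys} gives
$$\sum_j\omega_j(b_{j,i}-b_{j,i+1})\leq Z\ell^{\ell-i}+Z^2\sum_{h=i+1}^{\ell}y_h^{h-i+1}.$$
The terms on the left are non-negative. Hence
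$$y_i\leq y_{i+1}+Z^3\sum_{h=i+1}^{\ell+1}y_h^{h-i+1}\leq y^4\max_{h>i}y_h^{h-i+1}.$$
Since $(a+1)6^{-a}\leq1/3$ for integers $a\geq1$, downward induction yields $y_i\leq y^{6^{\ell+1-i}}$ for $1\leq i\leq\ell+1$.

For $t\geq y_1$, the difference $H_{O_j}(t-\delta_j)-P_j(t-\delta_j)$ is the number of zero-dimensional cones of $O_j$ of degree $t-\delta_j$. By \eqref{identity} and \eqref{polys} the weighted sum of these numbers vanishes, so each of them does. Thus all cones have degree less than $y_1$, and $b_{j,0}\leq y_1\leq y^{6^\ell}$.
\end{proof}

\section{Preliminaries on Algebras and Instances}

\subsection{Finite algebras}
An algebra is \textbf{idempotent} if its operations satisfy $f(x,\dots,x)=x$. Its congruence classes are then subuniverses. A \textbf{polynomial} is a term operation in which some arguments have been replaced by constants, and an algebra is \textbf{polynomially complete} if every operation on it is a polynomial. Given a ternary term $t$, a subuniverse $C$ of $B$ is \textbf{$t$-absorbing} if $t(b_1,b_2,b_3)\in C$ whenever at least two of $b_1,b_2,b_3\in B$ lie in $C$. This property passes to images and preimages under surjective homomorphisms.

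We quote two results. The first is due to Zhuk \cite{Z1,Z2}; see also \cite{BBBKZ}. Case (a) combines his binary absorbing and central cases, and (b) includes his description of subdirect powers in the polynomially complete case.

\begin{theorem}\label{types}
Let $B$ be a finite idempotent algebra with a WNU term operation and $\#B\geq2$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] For some ternary term $t$, $B$ has a non-empty proper $t$-absorbing subuniverse.
\item[(b)] $B$ has a polynomially complete quotient $D=B/\sigma$, $\#D\geq2$, such that every subdirect subuniverse of a finite power of $D$ is defined by conditions $x_j=\varphi(x_i)$ with permutations $\varphi$ of $D$.
\item[(c)] $B$ has a quotient $D=B/\sigma$, $\#D\geq2$, which is a vector space over some $\F_p$, and on which some term $m(x,y,z)$ acts as $x-y+z$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Barto and Kozik \cite{BK1}]\label{cyclic}
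A finite idempotent algebra $A$ with a WNU term operation has, for every prime $q>\#A$, a $q$-ary term operation invariant under cyclic permutations of its arguments.
\end{theorem}

\subsection{Instances and reductions}\label{setting}
\emph{In the rest of this section and in Sections~4 and~5, $A$ is a finite idempotent algebra with a WNU term operation, and $k\geq1$ is fixed.} We consider periodic instances whose relations are arbitrary subuniverses of $A^j$ with $j\leq k$. The symbol $\Pn$ denotes a quantity bounded by $n^{2^{cd}}$, where $c$ depends only on $A$ and $k$. Bounds of this form are preserved by a bounded number of sums, products, $d$-th powers and substitutions.

Fix a satisfiable instance of size $n$. Its solution set $X\subseteq A^V$ is a compact translation-invariant subalgebra. Polynomials of $X$ act coordinatewise. For $w\in V$ and $C\subseteq A$ put
$$A_w=\pr_wX,\qquad[w,C]=\{x\in X:x_w\in C\}.$$
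Two variables are \textbf{adjacent} if they lie in a common scope.

\begin{lemma}\label{primes}
If there is a periodic solution, then there is one with a period all of whose prime factors are at most $\#A$.
\end{lemma}

\begin{proof}
Let $x$ have period $qM$, with $q>\#A$ prime, and let $e_i$ be the $i$-th unit vector. Apply a cyclic term to the translates of $x$ by $0,Me_i,\dots,(q-1)Me_i$. The result is a solution invariant under $Me_i$ and under every translation fixing $x$. Doing this for $i=1,\dots,d$ gives period $M$.
\end{proof}

Let $B$ be a subuniverse of $A$ with $\#B\geq2$ and $\#A_w\leq\#B$ for all $w$. A \textbf{$B$-reduction of period $N$} is an $N\Z^d$-invariant family of subuniverses $C_w\subseteq A_w$, all different from $B$, such that $X\cap\prod_wC_w\neq\emptyset$. Adjoin the constraints $x_w\in C_w$ and identify $N\Z^d$ with $\Z^d$. This produces a satisfiable periodic instance of size at most $2nN^d$, in which $B$ is not the set of values of any variable.

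\section{Degree Bounds for Coset Constraints}

This section proves Theorem~\ref{coset}. We refer to the conditions $x|_S\in H_S$ as the \textbf{homogeneous} ones.

\subsection{Two families of indices}
Let $S_1,\dots,S_s$ be the scopes of the given constraints. Put $\delta=dn$ and $\Delta_t=\{v\in\N^d:\abs v\leq t\}$, so that $S_i\subseteq\Delta_\delta\times\{1,\dots,r\}$. For $u\in\Z^d$, the \textbf{window} $(u,t)$ consists of the variables $(u+v,j)$ with $v\in\Delta_t$ and the scopes $S_i+u+v$ with $v\in\Delta_{t-\delta}$. Order the variables $(v,j)$ lexicographically by $(j,v)$, and the scopes $S_i+v$ lexicographically by $(i,v)$. Both orders are translation-invariant.

For $\alpha=(\alpha_0,v)\in\N\times\N^d$ we define two kinds of positive integers.
\begin{itemize}
\item In the window $(0,\abs\alpha)$, take the homogeneous solutions equal to $1$ at all variables preceding $(v,j)$. Let $\varphi_j(\alpha)$ be the number of values they take at $(v,j)$.
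\item In the window $(0,\abs\alpha+\delta)$, take the solutions of the homogeneous conditions preceding $S=S_i+v$, and let $P$ be their projection to $S$. Put $\psi_i(\alpha)=[P:P\cap H_S]$.
\end{itemize}
For linear equations, $\varphi_j$ records the standard monomials of the module of relations, and $\psi_i$ those of the ideal quotients used in \cite[Section~3]{AL}.

By stationarity, the same numbers result if the window and the position are both translated. If $\alpha=\alpha'+(\beta_0,u)$ in $\N^{d+1}$, then the windows $(u,\abs{\alpha'})$ and $(u,\abs{\alpha'}+\delta)$ are contained in $(0,\abs\alpha)$ and $(0,\abs\alpha+\delta)$, respectively. Restricting solutions therefore gives
\begin{equation}\label{monotone}
\varphi_j(\alpha)\leq\varphi_j(\alpha'),\qquad\psi_i(\alpha)\leq\psi_i(\alpha')\qquad\text{whenever $\alpha'\leq\alpha$.}
\end{equation}

\begin{lemma}\label{corners}
For all $i$ and $\alpha$ there is $\alpha'\leq\alpha$ with $\psi_i(\alpha')=\psi_i(\alpha)$ and $\abs{\alpha'}+\delta\leq R$.
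\end{lemma}

\begin{proof}
Put $g=\prod_j\#G_{(0,j)}$. The group of all assignments on the window $(0,t)$ has order $g^{\#\Delta_t}$. Descend from it to the trivial group, first imposing the homogeneous conditions in order and then setting the variables to $1$ in order. Multiplying the indices, we obtain
$$g^{\binom{t+d}d}=\prod_i\prod_{\abs\alpha=t-\delta}\psi_i(\alpha)\cdot\prod_j\prod_{\abs\alpha=t}\varphi_j(\alpha).$$
All factors are at most $\gamma^k$. By \eqref{monotone}, the sets $\{\varphi_j\geq a\}$ and $\{\psi_i\geq a\}$, for $2\leq a\leq\gamma^k$, are down-sets in $\N^{d+1}$. Take logarithms and write $\log b=\sum_{a=2}^b\log\frac a{a-1}$. This gives an identity \eqref{identity} with $\ell=d+1$, weights in $[\gamma^{-k},1]$, shifts $0$ or $\delta$, and $\omega=\log g$. Lemma~\ref{weighted} applies with $Z=2dn\gamma^k$. So all corners have degree at most $(3dn\gamma^k)^{6^{d+1}}\leq R-\delta$.

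If $\psi_i(\alpha)=\gamma^k$, take $\alpha'=0$. Otherwise take a corner $\alpha'\leq\alpha$ of the down-set $\{\psi_i\geq\psi_i(\alpha)+1\}$, and use \eqref{monotone}.
\end{proof}

\subsection{Proof of Theorem~\ref{coset}}
By compactness it suffices to satisfy the conditions in each window, and by stationarity we may take the window to be $(0,t)$. We impose its conditions one at a time.

Suppose $x$ satisfies those preceding $S=S_i+v$. Put $\alpha=(t-\delta-\abs v,v)$ and write $\alpha=\alpha'+(\beta_0,u)$ with $\alpha'$ as in Lemma~\ref{corners}. The small window $(u,\abs{\alpha'}+\delta)$ has $S$ among its scopes. It lies in a cube of side $R$, so its conditions have a solution $y$.

Let $P$ and $P'$ be the projections to $S$ of the solution groups of the homogeneous conditions preceding $S$, in the large and the small window respectively. Then $P\subseteq P'$. The sets $PH_S$ and $P'H_S$ consist of $\psi_i(\alpha)$ and $\psi_i(\alpha')$ left cosets of $H_S$, so they are equal. Now $(x^{-1}y)|_S\in P'$. Hence $y|_S=(xz)|_S\,h$, where $h\in H_S$ and $z$ satisfies the homogeneous conditions preceding $S$ in the large window. So $xz$ satisfies the conditions preceding $S$, and also $(xz)|_S\in g_SH_S$. \qed

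\section{Affine Quotients}

We return to the setting of Section~\ref{setting}, and assume that $B$ satisfies (c) of Theorem~\ref{types}. Put $W=\{w:A_w=B\}$, which we may assume non-empty, and let $Y$ be the image of $X$ in $D^W$. It is closed, translation-invariant, and closed under $x-y+z$. Thus $Y$ is a coset of the subspace $L=Y-Y$.

\subsection{The range of the equations}

\begin{prop}\label{range}
There is $R\leq\Pn$ such that every $y\in D^W$ which agrees on each cube of side $R$ with some element of $Y$ belongs to $Y$.
\end{prop}

\begin{proof}
Let $R$ be as in Theorem~\ref{coset}, with $\gamma=(\#A)!$. It suffices to prove the statement for $L$ in place of $Y$.

\emph{Step 1: a monoid mapping onto $L$.} Let $\mathcal M$ be the set of families $f=(f_w)_{w\in V}$ of maps $f_w\colon A_w\to A_w$ with two properties: $f$ maps $\pr_SX$ into itself for every scope $S$, and for $w\in W$ the map $f_w$ induces a translation of $D$, by a vector $\tau_w(f)$. This is a compact, translation-invariant monoid, and $\tau\colon\mathcal M\to D^W$ is a homomorphism. Each $f\in\mathcal M$ maps $X$ into $X$, so $\tau(f)\in L$. Conversely, for $a,b\in X$ the family $f_w=m(\,\cdot\,,a_w,b_w)$ belongs to $\mathcal M$, and $\tau(f)$ is the difference of the images of $b$ and $a$. Hence $\tau(\mathcal M)=L$.

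\emph{Step 2: a stationary system of groups.} For each $w$, the elements of $\mathcal M$ minimizing $\#f_w(A_w)$ form a non-empty closed two-sided ideal. Finitely many such ideals intersect, as one sees by taking a product. So some $f$ lies in all of them. Its power $e=f^{(\#A)!}$ is idempotent, and thus $\tau(e)=0$. Put
$$U_w=e_w(A_w),\qquad Q_S=e(\pr_SX)=\pr_SX\cap\prod_{w\in S}U_w.$$
By minimality, every element of $\mathcal M$ is injective on every $U_w$.

Let $G_w$ be the group of all permutations of $U_w$ if $w\notin W$, and the group of those keeping each element in its $\sigma$-class if $w\in W$. Let $H_S$ be the stabilizer of $Q_S$ in $\prod_{w\in S}G_w$.

For $\lambda\in\Z^d$ we have $A_{w+\lambda}=A_w$, and the translate of $e$ by $-\lambda$ lies in $\mathcal M$. So $e_w$ maps $U_{w+\lambda}$ injectively into $U_w$, and these maps send $Q_{S+\lambda}$ into $Q_S$. Replacing $\lambda$ by $-\lambda$ and counting shows that all these maps are bijections. For $w\in W$ they keep each element in its $\sigma$-class. Conjugation by them shows that $(G_w,H_S)$ is stationary.

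\emph{Step 3: lifting.} Let $z\in D^W$ agree on each cube of side $R$ with an element of $L$. We look for permutations $g_w$ of $U_w$ which together preserve every $Q_S$, and which for $w\in W$ shift $\sigma$-classes by $z_w$. On a cube these requirements can be met: choose $f\in\mathcal M$ with $\tau(f)=z$ there, and restrict $e\circ f$ to the sets $U_w$.

In particular, the permitted values of $g_w$ form a left coset $g_w^*G_w$. Write $g_w=g_w^*h_w$. For each scope $S$, the tuples $(h_w)_{w\in S}$ for which $Q_S$ is preserved form a left coset of $H_S$. By Theorem~\ref{coset} the requirements can be met on all of $V$. Then $g\circ e\in\mathcal M$ and $\tau(g\circ e)=z$, so $z\in L$.
\end{proof}

\subsection{Periodic solutions of linear equations}
Let $K=\F_p[t_1,\dots,t_d]$ and $\mathfrak a=(t_1-1,\dots,t_d-1)$. We need an effective Artin--Rees lemma. It follows from the degree bound of \cite{Du}, \cite[Theorem~0.1]{AL}: for any monomial ordering, an ideal generated in degree at most $\delta$ in $\ell$ variables has a Gr\"obner basis of degree at most $2(\delta^2/2+\delta)^{2^{\ell-1}}$.

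\begin{lemma}\label{AR}
Let $U\subseteq K^h$ be a submodule generated in degree at most $\delta$, and let $q>E:=2(\delta+h+1)^{2^{d+3}}$. Then $U\cap\mathfrak a^qK^h\subseteq\mathfrak aU$.
\end{lemma}

\begin{proof}
Use the coordinates $s_i=t_i-1$. Homogenize the generators of $U$ with a new variable $s_0$, and replace the $j$-th basis vector by $u^{j-1}v^{h-j}$. They then generate an ideal $I$ of $\F_p[s_0,\dots,s_d,u,v]$, homogeneous both in the $s_i$ and in $u,v$. Take a bihomogeneous Gr\"obner basis of $I$ of degree at most $E$, for a lexicographic ordering with $s_0$ largest.

If $f\in U\cap\mathfrak a^qK^h$, then some homogenization $F$ of $f$ lies in $I$. Division gives $F=\sum a_ig_i$. Here the $g_i$ are basis elements of degree $h-1$ in $u,v$, the $a_i$ are terms in $s_0,\dots,s_d$, and each $a_ig_i$ has the bidegree of $F$ and leading monomial at most that of $F$. By the choice of ordering, this leading monomial has degree at least $q$ in $s_1,\dots,s_d$. Since $\deg g_i<q$, each $a_i$ involves one of $s_1,\dots,s_d$. Setting $s_0=1$ yields $f\in\mathfrak aU$.
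\end{proof}

\begin{prop}\label{affine}
In case \textup{(c)} there is a $B$-reduction of period at most $\Pn$.
\end{prop}

\begin{proof}
Identify $D^W$ with the space of maps $y\colon\Z^d\to\F_p^h$, where $h\leq n\,\#A$. For a vector of Laurent polynomials $f=\sum_vf_vt^v$ put $\langle f,y\rangle=\sum_vf_v\cdot y(v)$. By Proposition~\ref{range}, $Y$ is defined by equations
$$\langle t^vf_i,y\rangle=c_i\qquad(v\in\Z^d),$$
with finitely many $f_i\in K^h$ of degree at most $dR$ and $c_i\in\F_p$. Let $U$ be the submodule generated by the $f_i$. Choose a power $q\leq\Pn$ of $p$ to which Lemma~\ref{AR} applies.

Fix $y^0\in Y$. The linear form $\langle\,\cdot\,,y^0\rangle$ vanishes on $\mathfrak aU$. So its restriction to $U$ extends to a linear form on $K^h$ vanishing on $\mathfrak a^qK^h$. As $t_i^q-1=(t_i-1)^q$, this form equals $\langle\,\cdot\,,y\rangle$ for a map $y$ of period $q$. Then $y$ satisfies the equations with $v\in\N^d$, and hence all of them. Let $C_w$ be the $\sigma$-class $y_w$ for $w\in W$, and $C_w=A_w$ for $w\notin W$.
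\end{proof}

\section{Absorption and Polynomially Complete Quotients}

\subsection{Conflicts travel along paths}
The following lemma explains an incompatibility between two distant variables in terms of adjacent ones.

\begin{lemma}\label{path}
Let $Y_0=[u,C]$ and $Y_1=[u',C']$ be non-empty and disjoint. Suppose that a ternary polynomial $t$ of $X$ maps each triple from $Y_0\cup Y_1$ with at least two entries in $Y_i$ into $Y_i$, for $i=0,1$. Then $u$ and $u'$ are joined by a path of adjacent variables $w$, all satisfying $\pr_wY_0\cap\pr_wY_1=\emptyset$.
\end{lemma}

\begin{proof}
Let $T$ be the set of all $w$ with this property; it contains $u$ and $u'$. We first find $a\in Y_0$ and $b\in Y_1$ which agree outside $T$. By compactness it suffices to make them agree on a finite set $E\subseteq V\setminus T$. Let $\bar Y_0,\bar Y_1$ be the projections of $Y_0,Y_1$ to $E\cup\{u,u'\}$. They are finite and disjoint.

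Call a self-map of $\bar Y_0\cup\bar Y_1$ \emph{admissible} if it is built from $t$ and constants in this set, and maps each $\bar Y_i$ into itself. Choose an admissible $e$ whose image $U$ has least size. Passing to a power, we may assume that $e$ is idempotent. By minimality, an admissible map sending $U$ into $U$ permutes $U$. Put $U_i=U\cap\bar Y_i$.

Fix $a\in U_0$ and let $f(x,y)=e(t(x,y,a))$. For $y\in U_1$ the map $f(\,\cdot\,,y)$ is admissible, so it permutes $U$. Let $g(\,\cdot\,,y)$ be the $(\#U)!$-th iterate of $f(\,\cdot\,,y)$, for arbitrary $y$. Then $g(x,y)=x$ for $x\in U$ and $y\in U_1$. For $x\in U_1$ the map $g(x,\,\cdot\,)$ is also admissible with values in $U$, hence injective on $U$. But it is constant on $U_1$. Thus $U_1=\{b\}$ for some $b$, and by symmetry $U_0=\{a\}$. If $w\in E$, some $x\in\bar Y_0$ and $x'\in\bar Y_1$ agree at $w$. Since $e$ acts coordinatewise, $a_w=e(x)_w=e(x')_w=b_w$, as desired.

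Now let $a\in Y_0$ and $b\in Y_1$ agree outside $T$, and let $T_0$ be the connected component of $u$ in $T$. Let $z$ equal $a$ on $T_0$ and $b$ elsewhere. On a scope meeting $T_0$ it agrees with $a$, and on any other scope with $b$. So $z\in X$. If $u'\notin T_0$, then $z\in Y_0\cap Y_1$, a contradiction.
\end{proof}

\subsection{Separating a vector from a lattice}

\begin{lemma}\label{lattice}
Let $H\leq\Z^d$ be generated by vectors of maximum norm at most $h$, where $h\geq1$, and let $z$ have maximum norm at most $h$. If $z\notin H+M\Z^d$, then there is a prime $q\mid M$ such that $z\notin H+q^j\Z^d$ whenever $q^j>d!\,h^d$.
\end{lemma}

\begin{proof}
Let $\bar z$ be the image of $z$ in $G=\Z^d/H$. By the Chinese remainder theorem, $\bar z\notin q^iG$ for some prime $q\mid M$ and some $i$. The order of the torsion subgroup of $G/\Z\bar z$ divides a non-zero minor of a matrix with entries bounded by $h$, so it is at most $d!\,h^d$. Suppose $\bar z=q^jg$ with $q^j>d!\,h^d$. Then the image of $g$ in $G/\Z\bar z$ has order $q^e$ with $e<j$, say $q^eg=a\bar z$. Hence $\bar z=q^{j-e}a\bar z$. Iterating gives $\bar z\in q^iG$, a contradiction.
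\end{proof}

\subsection{Construction of the reduction}

\begin{prop}\label{boolean}
If $B$ satisfies \textup{(a)} or \textup{(b)} of Theorem~\ref{types}, then there is a $B$-reduction. If the instance has a periodic solution, then there is a $B$-reduction of period at most $\Pn$.
\end{prop}

\begin{proof}
\emph{Step 1: an invariant measure.} Consider the translation-invariant Borel probability measures on $X$. They exist because $X$ is compact and $\Z^d$ is amenable. If there is a periodic solution, fix a period $M$ as in Lemma~\ref{primes}, and consider only the measures carried by solutions of period $M$.

In either case the class of measures is convex. So it contains a measure $\mu$ for which all the sets $A'_w=\{a:\mu[w,\{a\}]>0\}$ are as large as possible. The image of a product of copies of $\mu$ under an operation of $A$ is again in the class. Hence each $A'_w$ is a subuniverse. Adjoin the constraints $x_w\in A_w'$. This at most doubles the size, and a $B$-reduction of the new instance is one of the old. We may therefore assume $A_w=A_w'$ for all $w$. Put $W=\{w:A_w=B\}$.

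\emph{Step 2: a Helly property.} Call a subset of $B$ \emph{strong} if it is a non-empty proper $t$-absorbing subuniverse, in case (a), or a $\sigma$-class, in case (b). Consider sets $[w,C]$ with distinct $w\in W$ and strong $C$. If they meet pairwise, then they have a common point. By compactness it is enough to check this for finitely many. In case (b) it follows from the description of subdirect powers. In case (a) use induction: if $x^i$ lies in all the sets except possibly the $i$-th, for $i=1,2,3$, then $t(x^1,x^2,x^3)$ lies in all of them.

For $u\in W$ choose a strong set $C_u$ maximizing $\mu[u,C_u]$, depending only on the $\Z^d$-orbit of $u$. Then $\mu[u,C_u]>0$.

\emph{Step 3: conflicts between translates.} Form a graph on the pairs $(w,P)$ with $w\in V$ and $P\subseteq A$. Join $(w,P)$ to $(w',P')$ if $w,w'$ are adjacent and $[w,P]=[w',P']$ up to a null set. This graph is translation-invariant.

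Let $u\in W$, $C=C_u$ and $u'=u+\lambda$, and suppose that $Y_0=[u,C]$ and $Y_1=[u',C]$ are disjoint. We claim that $(u,C)$ is connected to $(u',P)$ for some $P$ disjoint from $C$.

Lemma~\ref{path} applies to $Y_0,Y_1$. In case (a) this is clear. In case (b), the projection of $X$ to $u,u'$ is, modulo $\sigma$, the graph of a permutation. So $Y_1=[u,C']$ for a class $C'\neq C$. Choose a polynomial of $D$ acting as the majority operation on $\{C,C'\}$, and lift it along the surjection $X\to D$, $x\mapsto x_u/\sigma$.

Let $w$ lie on the path given by the lemma, and put $P_w=\pr_wY_0$. Then $[w,P_w]$ contains $Y_0$ and is disjoint from $Y_1$. Also $P_u=C$ and $P_{u'}\cap C=\emptyset$. So the claim follows once we show that $[w,P_w]=Y_0$ up to a null set.

In case (a), $[w,P_w]$ is $t$-absorbing in $X$. Its projection $C''$ to $u'$ is disjoint from $C$, and is therefore strong. By the choice of $C$,
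$$\mu(Y_0)\leq\mu[w,P_w]\leq\mu[u',C'']=\mu[u,C'']\leq\mu(Y_0).$$
In case (b), suppose $x\in Y_0$ and $x'\in X\setminus Y_0$ agree at $w$. Lift a unary polynomial of $D$ which fixes $C$ and sends $x'_u/\sigma$ to $C'$. It maps $x$ into $Y_0$ and $x'$ into $Y_1$, and the images agree at $w$. This is impossible, so $[w,P_w]=Y_0$.

\emph{Step 4: the period.} For $u\in W$ and $P\subseteq A$, let $Z_{u,P}$ be the set of $\lambda$ such that $(u+\lambda,P)$ is connected to $(u,C_u)$. Then $H_u=Z_{u,C_u}$ is a subgroup, and each non-empty $Z_{u,P}$ is a coset of it. Our graph has at most $\nu=n2^{\#A}$ orbits of vertices, and its edges have displacement at most $n$. A spanning forest of the quotient graph shows that $H_u$ is generated by vectors of norm at most $h=2\nu n$, and that each non-empty $Z_{u,P}$ contains a vector of norm at most $h$.

Suppose $P\cap C_u=\emptyset$. Then $0\notin Z_{u,P}$, because $\mu[u,C_u]>0$. There are finitely many such cosets, and finitely generated abelian groups are residually finite. So there is an $N$ for which $N\Z^d$ misses all of them.

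If $\mu$ is carried by solutions of period $M$, then $[u+\lambda,P]=[u,P]$ up to a null set for $\lambda\in M\Z^d$. Hence $M\Z^d$ misses these cosets. By Lemma~\ref{lattice} we may then take for $N$ the product, over the primes $q\leq\#A$, of the least power of $q$ exceeding $d!\,h^d$. This $N$ is at most $\Pn$.

By Step 3, for each $u\in W$ the sets $[u+\lambda,C_u]$ with $\lambda\in N\Z^d$ meet pairwise.

\emph{Step 5: greedy choice.} Let $W_1,\dots,W_m$ be the orbits of $N\Z^d$ on $W$. We define non-empty $N\Z^d$-invariant subalgebras $X=X_0\supseteq X_1\supseteq\cdots\supseteq X_m$. If $\pr_wX_{j-1}\neq B$ for $w\in W_j$, put $X_j=X_{j-1}$. Otherwise put
$$X_j=X_{j-1}\cap\bigcap_{w\in W_j}[w,C_w].$$
In the second case each new set meets $X_{j-1}$, hence every set used earlier, and the new sets meet each other by Step 4. So $X_j\neq\emptyset$ by Step 2. The projections $\pr_wX_m$ form a $B$-reduction of period $N$.
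\end{proof}

\section{Proof of Theorem~\ref{main} and its Corollaries}

\subsection{Passing to a core}\label{core}
Let $e$ be an idempotent endomorphism of $(A,\Gamma)$ with smallest image, and restrict the relations of $\Gamma$ to $e(A)$. The resulting language is a \textbf{core}: all its endomorphisms are automorphisms. Applying $e$ to solutions shows that neither satisfiability nor the available periods change.

A WNU operation preserving $\Gamma$, followed by $e$, gives one for the core. It becomes idempotent after composition with the inverse of its diagonal. Conversely, a WNU operation for the core, preceded by $e$, gives one for $\Gamma$. So we may assume that $\Gamma$ is a core. We regard $A$ as the algebra of all idempotent operations preserving $\Gamma$, and let $k\geq1$ bound the arities in $\Gamma$.

\subsection{The period bound}

\begin{proof}[Proof of Theorem~\ref{main}]
List the subuniverses of $A$ with at least two elements as $B_1,\dots,B_m$, in order of non-increasing size. Suppose that in a satisfiable instance no $A_w$ is among $B_1,\dots,B_{j-1}$. Then $\#A_w\leq\#B_j$ for all $w$. Theorem~\ref{types} and Propositions~\ref{affine} and~\ref{boolean} supply a $B_j$-reduction. In the reduced instance no set of values is among $B_1,\dots,B_j$, since each has either stayed the same or become smaller than $B_j$.

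After $m$ steps all sets of values are singletons. The last instance then has a unique solution, which is necessarily invariant. It is a solution of the original instance, and its period is the product of the periods of the reductions. This proves that every satisfiable instance in the sense of Section~\ref{setting} has a periodic solution.

Now carry out the construction a second time. Every instance that occurs has a periodic solution, by what was just shown. So each reduction can be chosen with period at most $\operatorname{P}(n')$, where $n'$ is the current size, and the next size is again at most $\operatorname{P}(n')$. Since $m\leq2^{\#A}$, the final period is at most $\Pn$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sft}]
The subshift is defined by its set of patterns on a sufficiently large box. This set is a relation preserved by the WNU operation. Apply Theorem~\ref{main} to the language consisting of this relation.
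\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
Suppose $\Gamma$ is preserved by a WNU operation. The solutions of period $N$ are those of a finite instance of $\operatorname{CSP}(\Gamma)$ with $rN^d$ variables and $sN^d$ constraints. By \cite{Bu,Z1}, this instance can be decided in polynomial time. By Theorem~\ref{main} it suffices to try all $N\leq n^{2^{cd}}$, which takes polynomial time for fixed $d$.

For the converse we adapt the usual hardness reduction. Let $\Gamma$ be a core, as in Section~\ref{core}, preserved by no WNU operation. Then there are a subuniverse $B$ of $A$ and a surjection $\theta\colon B\to\{0,1\}$ under which every operation of $A$ induces a projection; see \cite{BJK,MM}, and \cite{Z2} for this form. The relation
$$R=\{(a,b,c)\in B^3:\theta(a)+\theta(b)+\theta(c)=1\}$$
is thus preserved by $A$. Hence it is defined by an existentially quantified conjunction of relations from $\Gamma$, equalities, and conditions $x=a$ with $a\in A$ \cite{BJK}. No coordinate of $R$ is constant, and no two coordinates always agree. So after eliminating equalities by substitution, we may assume that none occur and that the conditions $x=a$ concern quantified variables only.

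Every Boolean relation can be defined, with auxiliary variables, from the relation $T=\{100,010,001\}$ \cite{Sc}. Encoding tiles by Boolean variables, we see from \cite{Be} that periodic instances over $\{T\}$ are undecidable in dimension $2$, and hence in dimension $d$.

Given such an instance, introduce variables $z_{v,a}$ for $v\in\Z^d$ and $a\in A$. Use constraints from $\Gamma$ to say that $a\mapsto z_{v,a}$ is an endomorphism, and that it remains one when any single $z_{v,a}$ is replaced by $z_{v+e_i,a}$. Endomorphisms of a core are bijective, so this forces $z_{v,a}=z_{v+e_i,a}$. Thus the $z_{v,a}$ describe a single automorphism, independent of $v$.

Now replace each constraint $T$ at position $v$ by the formula defining $R$, with fresh auxiliary variables, and with $z_{v,a}$ in place of any variable required to equal $a$. The result is a periodic instance over $\Gamma$. A solution of the given instance lifts along $\theta$ to a solution of the new one with $z_{v,a}=a$. Conversely, given a solution of the new instance, apply the inverse of its automorphism and then $\theta$ to solve the given one.
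\end{proof}

\end{document}
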